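\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\N{\mathbb{N}}
\def\T{\mathbb{T}}
\def\g{\mathfrak{g}}
\def\cT{\mathcal{T}}
\def\cD{\mathcal{D}}
\def\bJ{\mathbf{J}}
\def\bK{\mathbf{K}}

\title{Analytic conjugacy problem for homogeneous dynamical systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let a real-analytic diffeomorphism be $C^\infty$ conjugate to an affine map of a compact homogeneous space. We prove that the conjugacy is analytic when the affine map is diagonalizable and has summable correlations. On tori we find the size of Jordan blocks at which this stops being true, and we show that the local rigidity theorem of Damjanovi\'c and Katok fails in general in the analytic category.
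\end{abstract}

\section{Introduction}

Let $G$ be a connected Lie group of dimension $d$ with Lie algebra $\g$, let $\Lambda$ be a cocompact lattice, and set $M=G/\Lambda$. Let $a(x)=g_0\theta(x)$ be an affine map of $M$, where $g_0\in G$ and $\theta$ is an automorphism of $G$ with $\theta(\Lambda)=\Lambda$. Its linear part is $A=\mathrm{Ad}(g_0)\circ d\theta$. Assume that $f$ is a real-analytic diffeomorphism of a real-analytic manifold $M'$ and that
\begin{equation}\label{conj}
f\circ H=H\circ a
\end{equation}
for some $C^\infty$ diffeomorphism $H\colon M\to M'$. We ask whether $H$ must be analytic.

For Anosov systems, R. de la Llave \cite{Ll} proved the analyticity of solutions of the cohomological equation, and applied it to conjugacies. Regularity is then obtained along stable and unstable leaves, which gives no information in a center direction. Rigidity theory has since produced many $C^\infty$ conjugacies for systems that do have a center direction (e.g. \cite{FM,DK,VW}), and on tori a $C^1$ conjugacy is often known to be $C^\infty$ \cite{KSW}. Analytic local rigidity of isometric actions is studied in \cite{SZ}. To our knowledge, the passage from $C^\infty$ to analytic has remained open for partially hyperbolic affine maps, already for ergodic automorphisms of tori and for translations on $\mathrm{SL}_n(\R)/\Lambda$.

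Our main theorem needs no smallness assumption on $f$ or $H$.

\begin{thm}\label{main}
Assume that $A$ is diagonalizable over $\C$ and that $a$ has summable correlations (see Definition \ref{mix}). Then every $C^\infty$ diffeomorphism $H$ satisfying \eqref{conj}, with $f$ real-analytic, is real-analytic.
\end{thm}

Some assumption on Jordan blocks is necessary, and on tori we locate the threshold. A Jordan block is called \emph{neutral} if its eigenvalue has modulus one.

\begin{thm}\label{tori}
Let $A\in\mathrm{GL}_d(\Z)$ be ergodic, that is, without roots of unity as eigenvalues.
\begin{enumerate}[(i)]
\item If the neutral Jordan blocks of $A$ have size at most $2$, then every $C^\infty$ diffeomorphism $H$ of $\T^d$ such that $HAH^{-1}$ is analytic is itself analytic.
\item If $A$ has a neutral block of size at least $3$, then for any ergodic $A'$ (for instance $A'=A$) there are analytic diffeomorphisms arbitrarily close to $A\times A'$ which are $C^\infty$ conjugate, but not analytically conjugate, to $A\times A'$.
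\item There is an action of $\Z^2$ by automorphisms of $\T^{30}$, with all nonzero elements ergodic, and there are analytic actions arbitrarily close to it which are not analytically conjugate to it.
\end{enumerate}
In (ii) and (iii), closeness holds uniformly on any given complex strip.
\end{thm}

We do not know whether the factor $A'$ can always be omitted in (ii), and we do not treat Jordan blocks on other homogeneous spaces.

Let us recall two rigidity theorems. Damjanovi\'c and Katok \cite{DK} consider an action of $\Z^k$ by toral automorphisms having a subgroup $\Z^2$ whose nonzero elements are ergodic. They show that, for some $l$, every smooth action sufficiently $C^l$-close to it is $C^\infty$ conjugate to it. Fisher and Margulis \cite{FM} show the same, for $C^\infty$-close actions, for a class of actions that includes all affine actions of a lattice of $\mathrm{SL}_n(\R)$, $n\geq3$, on $G/\Lambda$ with $G$ real algebraic. By Theorem \ref{tori}(iii), the first theorem is false in the analytic category. On the other hand, applying Theorem \ref{main} or Theorem \ref{tori}(i) to a single element of the group gives the following.

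\begin{cor}
In either of these two settings, assume that some element of the unperturbed action satisfies the hypotheses of Theorem \ref{main} or of Theorem \ref{tori}(i). Then every analytic action which is close to it in the above smooth topology is analytically conjugate to it.
\end{cor}

This covers, for example, the left action of any lattice of $\mathrm{SL}_n(\R)$, $n\geq 3$, on $\mathrm{SL}_n(\R)/\Lambda$, which has no Anosov element.

The idea comes from the work of Stolovitch and Wu \cite{SW} on neighborhoods of complex tori. They use the conjugacy equation and its inverse to bound the unknown on translates of a Reinhardt domain. They then pass to the logarithmically convex hull of these translates, which makes up for the domain lost at each step of their induction. We translate by the powers of $A$ instead of by deck transformations. In a center direction the hull is no larger than the initial domain. It does contain that domain, however, and this suffices when combined with a quadratic scheme. The counterexamples occur where this inclusion breaks down.

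Other ingredients are classical. Doubling the order at each step goes back to Brjuno and R\"ussmann, and reducing the linearized equation by the derivative of the conjugacy to Moser and Zehnder. Mixing is used to bound solutions of cohomological equations in \cite{KS,FKS}, sums along dual orbits in \cite{Ve,DK}, and exponential weights depending on a parameter in \cite{FT}.

Section 2 introduces the norms and contains the linear estimates. Theorem \ref{main} is proved in Section 3, and Theorem \ref{tori} in Section 4.

\section{Setting}

Integrals are taken with respect to the Haar probability measure of $M$, which $a$ preserves. We regard $X\in\g$ as the vector field $Xu(x)=\frac{d}{dt}u(\exp(tX)x)|_{t=0}$. Then $\int Xu=0$, and
\begin{equation}\label{equiv}
a(\exp(\xi)x)=\exp(A\xi)a(x),\qquad X(u\circ a)=((AX)u)\circ a .
\end{equation}
In Sections 2 and 3, $X_1,\dots,X_d$ is a basis of $\g\otimes\C$ with $AX_i=\lambda_iX_i$, and $\xi_1,\dots,\xi_d$ are the corresponding coordinates. For a word $I=(i_1,\dots,i_k)$ we write $X_I=X_{i_1}\cdots X_{i_k}$ and $|I|=k$. For $u\in C^\infty(M,\C)$ we set
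$$
\|u\|_p=\sum_{|I|\leq p}\frac{\sup|X_Iu|}{|I|!}\quad(p\geq0),\qquad
\|u\|_{-p}=\sup_{\|v\|_p\leq1}\Big|\int uv\Big|\quad(p\geq1).
$$
Leibniz's rule gives $\|uv\|_{\pm p}\leq\|u\|_{\pm p}\|v\|_p$, and we have $\|u\|_{-p}\leq\|u\|_0$. The norm of a vector or matrix is the sum of the norms of its entries.

\begin{defn}\label{mix}
The map $a$ has summable correlations if there are an integer $\sigma\geq1$ and $C>0$ such that, for all smooth $u,v$,
\begin{equation}\label{sum}
\sum_{j\in\Z}\Big|\int(u\circ a^j)\,v-\int u\int v\Big|\leq C\|u\|_\sigma\|v\|_\sigma .
\end{equation}
\end{defn}

\begin{remark}
Exponential mixing implies \eqref{sum}. Hence it holds for all ergodic automorphisms of tori and nilmanifolds \cite{GSp}. It also holds for the translation by $g_0$ when $G$ is simple with finite center and $\mathrm{Ad}(g_0)$ has an eigenvalue off the unit circle \cite{KM}.
\end{remark}

We work with formal series $u=\sum_{Q\in\N^d}u_Q(x)\xi^Q$ whose coefficients are smooth on $M$. For $s>0$, $p\in\Z$ and $k\in\N$ we set
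$$
\|u\|^k_{s,p}=\sum_{|Q|\leq k}\|u_Q\|_p\,s^{|Q|}.
$$
For $p\geq0$ these seminorms are submultiplicative. If $u$ has no term of degree $\leq m$, then
\begin{equation}\label{prod}
\|uv\|^{2m}_{s,\pm p}\leq\|u\|^{2m}_{s,\pm p}\,\|v\|^m_{s,p}.
\end{equation}
Set $\hat a(x,\xi)=(a(x),A\xi)$, so that $(u\circ\hat a)_Q=\lambda^Qu_Q\circ a$. Let $\cD$ be the derivation $\sum_i\xi_i(\partial_{\xi_i}-X_i)$, where $X_i$ acts on the variable $x$.

\begin{defn}
The Taylor lift of a smooth function $u$ is the Taylor series at $\xi=0$ of $u(\exp(\xi)x)$, namely
$$
\cT u=\sum_{k\geq0}\frac1{k!}\Big(\sum_i\xi_iX_i\Big)^ku .
$$
\end{defn}

The map $\cT$ is an algebra homomorphism, and it commutes with composition on the left by smooth maps. By its definition and \eqref{equiv},
\begin{equation}\label{lift}
\cD\,\cT u=0,\qquad \cT(u\circ a)=(\cT u)\circ\hat a .
\end{equation}

The first lemma recovers derivatives in $x$ at the price of a fixed number of orders in $\xi$.

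\begin{lemma}\label{horiz}
There are $s_*\in\,]0,1]$, an integer $l\geq1$ and $C>0$ such that, for all smooth $u$, all $k\geq l$ and $0<s\leq s_*$,
$$
\|\cT u\|^{k-l}_{s,\sigma}+\sum_i\|\cT(X_iu)\|^{k-l}_{s,\sigma}\leq C\Big(\frac ks\Big)^l\|\cT u\|^k_{s,-\sigma}.
$$
\end{lemma}

\begin{proof}
Write the curves $\exp(\xi)\exp(tX)$ and $\exp(tX)\exp(\xi)$ in exponential coordinates and differentiate at $t=0$. We get
$$
X_i\,\cT u=\sum_jc_{ij}(\xi)\,\partial_{\xi_j}\cT u,\qquad
\cT(X_iu)=\sum_jc'_{ij}(\xi)\,\partial_{\xi_j}\cT u,
$$
where $c_{ij},c'_{ij}$ are convergent series independent of $x$ and $u$. The $X_i$ commute with the $\partial_{\xi_j}$ and with functions of $\xi$. Hence $X_I\cT u$ and $X_I\cT(X_iu)$ are obtained from $\cT u$ by differential operators in $\xi$ alone, of order at most $|I|+1$, with convergent coefficients.

Next, for $l$ large enough and every smooth $v$,
$$
\|v\|_\sigma\leq C\sum_{|I|<l}\|X_Iv\|_{-\sigma}.
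$$
Indeed, the Sobolev space $W^{q,2}$ embeds in $C^\sigma$ for $q=\sigma+d$, so $\|\cdot\|_{-\sigma}$ dominates the norm of $W^{-q,2}$. If $\Delta$ is the sum of the squares of a real basis of $\g$, then $(1-\Delta)^q$ is an isomorphism from $W^{q,2}$ to $W^{-q,2}$. So $l=2q+1$ works.

Apply this inequality to each coefficient, and use $\|\partial_{\xi_j}v\|^{k-1}_{s,p}\leq\frac ks\|v\|^k_{s,p}$. It remains to choose $s_*$ such that the finitely many coefficient series converge absolutely on the closed polydisc of radius $s_*$.
\end{proof}

\begin{lemma}\label{compo}
Let $Z\colon M\to\R^e$ be smooth and let $P$ be real-analytic near $Z(M)$. There are $\delta,C>0$ such that, for all $k$ and $s$ and every formal series $v$ with no term of degree $0$ and $\|v\|^k_{s,\sigma}\leq\delta$, we have $\|P(Z+v)\|^k_{s,\sigma}\leq C$.
\end{lemma}

\begin{proof}
By definition $P(Z+v)=\sum_\beta(\partial^\beta P)(Z)\,v^\beta/\beta!$. Cauchy's estimates and the chain rule give $\|(\partial^\beta P)(Z)\|_\sigma\leq C\beta!\,R^{|\beta|}$ for some $R>0$. Take $\delta=1/(2R)$.
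\end{proof}

We now estimate the cohomological operator. No condition on the numbers $\lambda^Q-\nu$ is needed.

\begin{prop}\label{cohomo}
Let $\nu$ be an eigenvalue of $A$. There is $C>0$ such that, for all $k$ and $s$ and every formal series $w$ with no term of degree $0$,
$$
\|w\|^k_{s,-\sigma}\leq C\big(\|w\circ\hat a-\nu w\|^k_{s,\sigma}+\|\cD w\|^k_{s,0}\big).
$$
\end{prop}

\begin{proof}
Fix $Q\neq0$. Since $\int X_iu=0$ for all $u$, we have $|Q|\int w_Q=\int(\cD w)_Q$. This bounds the mean of $w_Q$.

Let $w^0$ and $g^0$ be obtained from $w_Q$ and $\nu^{-1}(w\circ\hat a-\nu w)_Q$ by subtracting their means, and set $\mu=\lambda^Q/\nu$. Then $\mu\,w^0\circ a-w^0=g^0$. Iterating this equation or its inverse gives
\begin{align*}
w^0&=-\sum_{j=0}^{n-1}\mu^j\,g^0\circ a^j+\mu^n\,w^0\circ a^n,\\
w^0&=\sum_{j=1}^{n}\mu^{-j}\,g^0\circ a^{-j}+\mu^{-n}\,w^0\circ a^{-n}.
\end{align*}
Use the first formula if $|\mu|\leq1$, and the second otherwise. Integrate against a smooth function and let $n\to\infty$. By \eqref{sum} the last term tends to $0$, and $\|w^0\|_{-\sigma}\leq C\|g^0\|_\sigma$ with $C$ independent of $Q$. Multiply by $s^{|Q|}$ and sum over $Q$.
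\end{proof}

\begin{remark}
This is the hull argument of \cite{SW}, carried out on monomials. If the right hand side of the equation is known on a polydisc $\Delta_s$, the $j$-th terms of the two sums live on $A^{-j}\Delta_s$ and $A^j\Delta_s$. In general neither translate contains $\Delta_s$, but their logarithmically convex hull does. Up to the twist by $\nu$, each monomial is estimated on the translate where it is larger.
\end{remark}

\section{Proof of the main result}

By the Morrey--Grauert theorem \cite{Gr}, we may assume that $M'$ is a compact analytic submanifold of some $\R^D$. The nearest point projection $\pi$ is analytic near $M'$, and for $y\in M'$ the map $D\pi(y)$ is the orthogonal projection onto $T_yM'$. Set $F=f\circ\pi$.

Define $J(x)\colon\g\to\R^D$ by $J(x)X=XH(x)$. It is injective, with image $T_{H(x)}M'$. Fix a real basis of $\g$ and set $K=(J^{t}J)^{-1}J^{t}$. Then $KJ=\mathrm{Id}$ and $JK=D\pi(H)$. Differentiating \eqref{conj} gives $DF(H)J=(J\circ a)A$. Since $DF(H)=DF(H)D\pi(H)$, we obtain
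\begin{equation}\label{red}
J\circ a=DF(H)JA^{-1},\qquad (K\circ a)\,DF(H)=AK .
\end{equation}

Set $Z=(H,J)$. By the first identity in \eqref{red}, $K\circ a$ is an analytic function of $Z$ near $Z(M)$, as is $K$. Let $\delta\in\,]0,1]$ be a constant for which Lemma \ref{compo} applies to these two functions, to $F$ and to $\pi$. We denote the Taylor lifts by
$$
\Phi=\cT H,\qquad \bJ=\cT J,\qquad \bK=\cT K .
$$
Our goal is to show that $\Phi$ converges.

\begin{prop}\label{double}
There is $C_0\geq1$ with the following property. If $m\geq l$, $0<s\leq s_*$ and $\|\cT Z-Z\|^m_{s,\sigma}\leq\delta$, then
$$
\|\cT Z\|^{2m-l}_{s,\sigma}\leq C_0\Big(\frac ms\Big)^l .
$$
\end{prop}

\begin{proof}
The constants below do not depend on $m$ or $s$. Let $\Psi$ be the sum of the terms of $\Phi$ of degree $\leq m$, and set
$$
U=\Phi-\Psi,\qquad w=\bK U,\qquad E=F(\Psi)-\Psi\circ\hat a .
$$
We have $\bK\circ\hat a=\cT(K\circ a)$, and $\Psi$ has no term of degree $>m$. So Lemma \ref{compo} gives
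\begin{equation}\label{bounds}
\|\bJ\|^m_{s,\sigma}+\|\bK\|^m_{s,\sigma}+\|\bK\circ\hat a\|^m_{s,\sigma}+\|F(\Psi)\|^{2m}_{s,\sigma}+\|\pi(\Psi)\|^{2m}_{s,\sigma}\leq C .
\end{equation}
The third term is a bound on the translate $A\Delta_s$, supplied by the conjugacy equation.

Applying $\cT$ to \eqref{conj}, \eqref{red} and the identities for $\pi$, we get
$$
F(\Phi)=\Phi\circ\hat a,\quad(\bK\circ\hat a)DF(\Phi)=A\bK,\quad\pi(\Phi)=\Phi,\quad D\pi(\Phi)=\bJ\bK .
$$
In degrees $\leq m$, the series $F(\Psi)$ agrees with $F(\Phi)$, hence with $\Psi\circ\hat a$. Thus $E$ is the part of $F(\Psi)$ of degree $>m$, and $\|E\|^{2m}_{s,\sigma}\leq C$.

Write $\equiv$ for equality in degrees $\leq2m$. Products of two components of $U$ are $\equiv0$. Therefore $F(\Psi)\equiv F(\Phi)-DF(\Phi)U$, that is, $E\equiv U\circ\hat a-DF(\Phi)U$. Multiplying by $\bK\circ\hat a$ gives
\begin{equation}\label{eq1}
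w\circ\hat a-Aw\equiv(\bK\circ\hat a)E .
\end{equation}
The same expansion for $\pi$ gives
\begin{equation}\label{eq2}
\Phi\equiv\pi(\Psi)+\bJ w .
\end{equation}
Let $\Phi_m$ be the homogeneous part of $\Phi$ of degree $m$. By \eqref{lift}, $\cD\Phi=0$ and $\cD\bK=0$. Hence $\cD U=-\cD\Psi=\sum_i\xi_iX_i\Phi_m$, and
\begin{equation}\label{eq3}
\cD w=\bK\sum_i\xi_iX_i\Phi_m .
\end{equation}

By \eqref{prod} and \eqref{bounds}, the right hand side of \eqref{eq1} is bounded for $\|\cdot\|^{2m}_{s,\sigma}$. Since $\sigma\geq1$, that of \eqref{eq3} is bounded for $\|\cdot\|^{2m}_{s,0}$. Proposition \ref{cohomo}, applied to the components of $w$ in the basis $X_1,\dots,X_d$, yields $\|w\|^{2m}_{s,-\sigma}\leq C$. As $w$ has no term of degree $\leq m$, we deduce from \eqref{eq2}, \eqref{prod} and \eqref{bounds} that
$$
\|\Phi\|^{2m}_{s,-\sigma}\leq C .
$$
The entries of $J$ are linear combinations of those of the $X_iH$. Lemma \ref{horiz} with $k=2m$ now gives the result.
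\end{proof}

We can now prove Theorem \ref{main}. Set $m_j=l+2^j$, so that $m_{j+1}=2m_j-l$. Choose $s_0\leq s_*$ such that $\|\cT Z-Z\|^{m_0}_{s_0,\sigma}\leq\delta/2$, and define a decreasing sequence $(s_j)$ by
\begin{equation}\label{radii}
\Big(\frac{s_{j+1}}{s_j}\Big)^{m_j}C_0\Big(\frac{m_j}{s_j}\Big)^l=\frac{\delta}{2^{j+2}} .
\end{equation}
We claim that
$$
\|\cT Z-Z\|^{m_j}_{s_j,\sigma}\leq\delta(1-2^{-j-1})\qquad\text{for all }j .
$$
Assume this for $j$. By Proposition \ref{double}, the terms of degree in $]m_j,m_{j+1}]$ contribute at most the left hand side of \eqref{radii} to the norm at radius $s_{j+1}$. This gives the claim for $j+1$.

Set $L_j=1+\log(1/s_j)\geq1$. Taking logarithms in \eqref{radii} gives
$$
L_{j+1}\leq\big(1+C(1+j)2^{-j}\big)L_j .
$$
Hence $(L_j)$ is bounded, and $s_j$ decreases to some $s>0$. It follows that
$$
\sum_{Q\neq0}\sup_M|\Phi_Q|\,s^{|Q|}\leq\delta .
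$$
For $\xi\in\g$ with all $|\xi_i|\leq s/2$ and $k\geq1$, we thus have $\sup|(\sum\xi_iX_i)^kH|\leq\delta\,k!\,2^{-k}$. Taylor's formula for $t\mapsto H(\exp(t\xi)x)$ shows that $H(\exp(\xi)x)$ is the sum of the convergent series $\Phi(x,\xi)$. Since $\xi\mapsto\exp(\xi)x$ is an analytic chart at $x$, the map $H$ is analytic. \qed

\section{The case of tori}

Let $\T^d=\R^d/2\pi\Z^d$, let $A$ be ergodic, and set $B=A^{t}$. We write $u=\sum\hat u(n)e^{i\langle n,x\rangle}$, so that $u\circ A$ has coefficient $\hat u(n)$ at the frequency $Bn$. By Katznelson's lemma \cite[Lemma 3]{Ka}, the stable and unstable components of $n\in\Z^d\setminus\{0\}$ have norm at least $c|n|^{-d}$. Hence there are $c>0$ and $\vartheta>1$ such that
\begin{equation}\label{katz}
|B^jn|\geq c\,\vartheta^{|j|}|n|^{-d}\qquad(j\in\Z,\ n\in\Z^d\setminus\{0\}).
\end{equation}

Given a norm $|\cdot|$ on frequencies, with dual norm $|\cdot|_*$, consider the Reinhardt domain
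$$
\Omega_s=\{(e^{ix_1},\dots,e^{ix_d}):|\mathrm{Im}\,x|_*<s\}.
$$
The supremum of $|z^n|$ on its translate $A^j\Omega_s$ is $e^{s|B^jn|}$. We first assume that the neutral blocks have size at most $2$.

\begin{lemma}\label{hull}
There is a Euclidean norm such that $j\mapsto|B^jv|^2$ is convex on $\Z$ for every $v\in\R^d$. In particular $\Omega_s$ lies in the logarithmically convex hull of $A^j\Omega_s\cup A^{-j'}\Omega_s$ for all $j,j'\geq0$.
\end{lemma}

\begin{proof}
It suffices to obtain $|Bv|^2+|B^{-1}v|^2\geq2|v|^2$ for a Hermitian norm on each complex Jordan block. If the eigenvalue has $|\lambda|\neq1$, then $|\lambda|^2+|\lambda|^{-2}>2$, and we choose a norm for which the nilpotent part is small. If $|\lambda|=1$, then $B^{\pm1}=\lambda^{\pm1}(1\pm\mathcal N)$ with $\mathcal N^2=0$, and the parallelogram law applies. Finally, convexity gives $|v|\leq\max(|B^jv|,|B^{-j'}v|)$, which is the statement on hulls.
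\end{proof}

We fix this norm. A \emph{weight} is a nondecreasing subadditive function $\phi\colon[0,\infty[\,\to[0,\infty[$. For $k\geq0$ we define the submultiplicative norm
$$
|u|_{\phi,k}=\sum_n|\hat u(n)|\,e^{\phi(|n|)}(1+|n|)^k .
$$

\begin{prop}\label{cohomo2}
There are $\tau\in\N$, $C>0$ and a linear operator $S$ such that $|Sg|_{\phi,0}\leq C|g|_{\phi,\tau}$ for every weight $\phi$, and $w=\hat w(0)+S(w\circ A-Aw)$ for every smooth $w\colon\T^d\to\R^d$.
\end{prop}

\begin{proof}
Let $n\neq0$. By Lemma \ref{hull} we can choose a sign such that $n_j=B^{\pm j}n$ satisfies $|n_j|\geq|n|$ for all $j\geq0$. According to this sign, set
$$
\widehat{Sg}(n)=\sum_{j\geq1}A^{j-1}\hat g(n_j)\qquad\text{or}\qquad\widehat{Sg}(n)=-\sum_{j\geq0}A^{-j-1}\hat g(n_j),
$$
and set $\widehat{Sg}(0)=0$. By \eqref{katz}, $\vartheta^j\leq C|n_j|^{d+1}$. So, for $\tau$ large enough, $\|A^{\pm1}\|^{j+1}\leq C2^{-j}|n_j|^{\tau-d-1}$. Since $\phi(|n_j|)\geq\phi(|n|)$, we get
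$$
|\widehat{Sg}(n)|\leq C\,|g|_{\phi,\tau}\,e^{-\phi(|n|)}(1+|n|)^{-d-1},
$$
which gives the estimate. If $g=w\circ A-Aw$, then $\hat g(Bn)=\hat w(n)-A\hat w(Bn)$. Both sums telescope to $\hat w(n)$, because $\hat w$ decays faster than any power.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tori}(i)]
After composing $H$ on the left with a linear automorphism, we may write $H=\mathrm{Id}+h$ and $f=HAH^{-1}=A+F$ on $\R^d$. Here $h$ and $F$ are periodic, $F$ is analytic, and
\begin{equation}\label{conjT}
h\circ A=Ah+F(x+h).
\end{equation}
Let $r=3\tau+6$. For $R\geq1$ and $s\geq0$, use the bounded weight $\phi(t)=s\min(t,R)$ and set
$$
\Theta(s)=|h|_{\phi,r}+|h\circ A|_{\phi,r}.
$$
This is a $C^1$ function of $s$, and $\Theta(0)$ does not depend on $R$. We shall find $s_0,C_1>0$, independent of $R$, such that
\begin{equation}\label{claim}
s\leq s_0,\quad\Theta(s)\leq\Theta(0)+1\quad\Longrightarrow\quad|h|_{\phi,r+1}+|h\circ A|_{\phi,r+1}\leq C_1 .
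\end{equation}
The last sum dominates $\Theta'(s)$. So \eqref{claim} implies $\Theta(s_1)\leq\Theta(0)+1$ for $s_1=\min(s_0,1/C_1)$. Letting $R\to\infty$ shows that $\hat h$ decays exponentially, which proves (i).

Assume therefore that $\Theta(s)\leq\Theta(0)+1$. The constants below do not depend on $R$, $s$ or $N$. For $N\geq1$, let $h_N$ be the part of $h$ with frequencies $|n|\leq N$, and set $u=h-h_N$. Then
\begin{equation}\label{tail}
|u|_{\phi,k}+|u\circ A|_{\phi,k}\leq CN^{k-r}\qquad(0\leq k\leq r).
\end{equation}

\emph{Step 1: compositions.} Set $Y=(h,Dh,(Dh)\circ A)$, and define $Y_N$ likewise from $h_N$. Let $P(x,y)$ be one of the following functions: $F(x+y_1)$ or one of its derivatives of order at most $2$, $(1+y_2)^{-1}$, or $(1+y_3)^{-1}$. For some $\delta>0$, these are holomorphic and bounded on the complex $\delta$-neighborhood of the graph of $Y$, for the maximum norm.

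Let $b=\max(1,\|B\|)$. By \eqref{tail}, we can fix $N_0$ such that $|Y-Y_{N_0}|_{\phi,0}\leq e^{-b}\delta/4$. Then
$$
P(x,Y_{N_0}(x)+y)=\sum_\beta P_\beta(x)y^\beta,\qquad|P_\beta|\leq C(2/\delta)^{|\beta|}
$$
on a fixed complex strip. Choose $s_0$ so small that $|P_\beta|_{\psi,k}\leq C_k(2/\delta)^{|\beta|}$ for every weight $\psi$ with $\psi(t)\leq2s_0t$. Since $|v^\beta|_{\psi,k}\leq|\beta|^{k+1}|v|_{\psi,k}|v|_{\psi,0}^{|\beta|-1}$ for $\beta\neq0$, we get for such weights
\begin{equation}\label{tame}
|P(x,Y_{N_0}+v)|_{\psi,k}\leq C_k(1+|v|_{\psi,k})\qquad\text{if }|v|_{\psi,0}\leq\delta/4 .
\end{equation}
Only the components of $v$ on which $P$ depends enter this estimate.

Let $s\leq s_0$ and $N\geq\max(N_0,1/s_0)$. Then \eqref{tame} applies with $\psi=\phi$ at all points of the segment from $Y_N$ to $Y$. It also applies at $Y_N$ with the larger weight $\phi^+(t)=\phi(t)+t/N$, because the frequencies of $Y_N$ have norm at most $bN$.

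\emph{Step 2: the linearized equation.} Set $H_N=\mathrm{Id}+h_N$, $J=DH_N$, $w=J^{-1}u$, and
$$
E=f(H_N)-H_N\circ A,\qquad\mathcal R=f(H)-f(H_N)-Df(H_N)u .
$$
We have $u\circ A-Df(H_N)u=E+\mathcal R$ and $DE=Df(H_N)J-(J\circ A)A$. Therefore
$$
w\circ A-Aw=g_1+g_2,\quad g_1=(J\circ A)^{-1}E,\quad g_2=(J\circ A)^{-1}(\mathcal R+DE\,w).
$$
Since $E=Ah_N+F(x+h_N)-h_N\circ A$, Step 1 gives $|g_1|_{\phi^+,\tau}\leq C$. We also have
$$
E=u\circ A-\int_0^1Df(H_N+tu)\,u\,dt,\qquad\mathcal R=\int_0^1(1-t)D^2F(H_N+tu)(u,u)\,dt .
$$
By \eqref{tail} and Step 1, it follows that
$$
|E|_{\phi,\tau+1}\leq CN^{\tau+1-r},\quad|w|_{\phi,\tau}\leq CN^{\tau-r},\quad|\mathcal R|_{\phi,\tau}\leq CN^{2\tau-2r}.
$$
Hence $|g_2|_{\phi,\tau}\leq CN^{2\tau+1-2r}$.

\emph{Step 3: gain of one derivative.} By Proposition \ref{cohomo2},
$$
u=J(\hat w(0)+Sg_1)+JSg_2 .
$$
The first term is bounded for $|\cdot|_{\phi^+,0}$, and the second is $O(N^{2\tau+1-2r})$ for $|\cdot|_{\phi,0}$. For $\varrho\geq N$ we deduce
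$$
\sum_{|n|>\varrho}|\hat h(n)|e^{\phi(|n|)}\leq C\big(e^{-\varrho/N}+N^{2\tau+1-2r}\big).
$$
For $\varrho$ larger than a fixed constant, take $N=\varrho^{3/4}$. Since $\frac34(2r-2\tau-1)=r+\frac94$, the right hand side is at most $C\varrho^{-r-2}$. Summing over dyadic values of $\varrho$, and bounding the remaining low frequencies by $\Theta(s)$, we get $|h|_{\phi,r+1}\leq C$. Then \eqref{conjT} and \eqref{tame} give $|h\circ A|_{\phi,r+1}\leq C$. This proves \eqref{claim}.
\end{proof}

We turn to the counterexamples, where $|\cdot|$ denotes any Euclidean norm. Condition \eqref{fail} below says that the hull of certain translates surrounding $\Omega_s$ does not contain $\Omega_{Cs/q}$.

\begin{lemma}\label{counter}
Let $\rho,\rho'$ be actions of $\Z^k$ by automorphisms of $\T^d$ and $\T^{d'}$, with all nonzero elements ergodic. Set $B^\kappa=\rho(\kappa)^{t}$. Assume that there is $C>0$ such that, for every integer $q\geq2$, some $\zeta\in\C^d$ satisfies
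\begin{equation}\label{fail}
|B^\kappa\zeta|<\frac Cq\,|\zeta|\qquad\text{for all }\kappa\in\Z^k\text{ with }\big||\kappa|-q\big|\leq1 .
\end{equation}
Then there are analytic actions, arbitrarily close to $\rho\times\rho'$ on any given strip, which are $C^\infty$ conjugate but not analytically conjugate to it.
\end{lemma}

\begin{proof}
Replacing $\zeta$ by its real or imaginary part and doubling $C$, we may take $\zeta$ real. Condition \eqref{fail} is open and homogeneous, so it holds for integer vectors $\zeta=n_q$ of arbitrarily large norm. Fix $v\in\R^{d'}\setminus\{0\}$ and set
$$
u_q(x)=e^{-|n_q|/\sqrt q}\sum_{|\kappa|\leq q}\cos\langle B^\kappa n_q,x\rangle\,\rho'(-\kappa)v,\qquad u=\sum_{q\geq2}u_q .
$$
Let $e$ be a standard generator of $\Z^k$. In $u_q\circ\rho(e)-\rho'(e)u_q$, all terms cancel except some with $||\kappa|-q|\leq1$. On the strip $|\mathrm{Im}\,x|\leq t$, this difference is therefore bounded by
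$$
C_q\exp\Big(|n_q|\Big(\frac{Ct}q-\frac1{\sqrt q}\Big)\Big),
$$
where $C_q$ does not depend on $n_q$. We choose the $n_q$ inductively, so large that
\begin{itemize}
\item $C_qe^{-|n_q|/(2\sqrt q)}\leq2^{-q}$ and $\|u_q\|_{C^q}\leq2^{-q}$;
\item the frequencies of $u_q$ are larger than all the previous ones.
\end{itemize}
Then $u$ is $C^\infty$, and each $u\circ\rho(e)-\rho'(e)u$ is entire. By ergodicity, $B^\kappa n_q\neq\pm n_q$ for $\kappa\neq0$. So $\hat u(n_q)=\frac12e^{-|n_q|/\sqrt q}\,v$, and $u$ is not analytic.

For $\epsilon\neq0$ set $H_\epsilon(x,y)=(x,y+\epsilon u(x))$. In the action $H_\epsilon(\rho\times\rho')H_\epsilon^{-1}$, the generator $e$ acts by
$$
(x,y)\mapsto\big(\rho(e)x,\ \rho'(e)y+\epsilon\,(u\circ\rho(e)-\rho'(e)u)(x)\big).
$$
This action is analytic, and it tends to $\rho\times\rho'$ on every strip as $\epsilon\to0$.

Suppose that it admits an analytic conjugacy $H'$. Then $H_\epsilon^{-1}H'$ is smooth and commutes with the ergodic automorphism $A_0=(\rho\times\rho')(e)$. Its periodic part $w$ is such that $w\circ A_0-A_0w$ is constant. Hence $\hat w(n)=A_0^j\,\hat w((A_0^{t})^jn)$ for $n\neq0$ and all $j$. By \eqref{katz} and the rapid decay of $\hat w$, this forces $\hat w(n)=0$. So $H_\epsilon^{-1}H'$ is affine and $H_\epsilon$ is analytic, a contradiction.
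\end{proof}

\begin{proof}[Proof of Theorem \ref{tori}(ii) and (iii)]
For (ii), write $B=\lambda\exp\mathcal N$ on a neutral block of size at least $3$, with $\mathcal N$ nilpotent. Choose $v_0$ with $\mathcal N^3v_0=0\neq\mathcal N^2v_0$, and set $\zeta=v_0-\frac{q^2}2\mathcal N^2v_0$. Then $|\zeta|\geq cq^2$, while
$$
B^j\zeta=\lambda^j\Big(v_0+j\,\mathcal Nv_0+\frac{j^2-q^2}2\,\mathcal N^2v_0\Big)=O(q)\qquad\text{for }\big||j|-q\big|\leq1 .
$$
So Lemma \ref{counter} applies with $k=1$.

For (iii), take a totally real cubic field and adjoin the square root of an element which is negative at exactly one embedding. The resulting field has four real places and one complex place. By Dirichlet's theorem, its units of relative norm one form a group of rank $4-2=2$. They have modulus one at the complex place.

A free subgroup of rank $2$ acts on the ring of integers, which gives $\rho'\colon\Z^2\to\mathrm{GL}_6(\Z)$. The eigenvalues of $\rho'(\kappa)$ are the conjugates of the corresponding unit. Thus all nonzero elements are ergodic, and there is a common eigenvector $v_0\in\C^6$ whose eigenvalues have modulus one.

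Let $\Z^2$ act by $T(\kappa)p(y)=p(y+\kappa)$ on the lattice of polynomials spanned by $1$, $y_1$, $y_2$ and $y_1^2+y_2^2$. Define $\rho$ on $\T^{24}$ by $B^\kappa=\rho'(\kappa)\otimes T(\kappa)$. Since $T(\kappa)$ is unipotent, the nonzero elements of $\rho$ are ergodic. The vector $\zeta=v_0\otimes(y_1^2+y_2^2-q^2)$ has norm at least $cq^2$, and
$$
B^\kappa\zeta=\rho'(\kappa)v_0\otimes\big(y_1^2+y_2^2+2\kappa_1y_1+2\kappa_2y_2+|\kappa|^2-q^2\big)=O(q)
$$
for $||\kappa|-q|\leq1$. Lemma \ref{counter} applies to the action $\rho\times\rho'$ on $\T^{30}$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{DK} D. Damjanovi\'c, A. Katok, Local rigidity of partially hyperbolic actions I. KAM method and $\Z^k$ actions on the torus, \emph{Ann. of Math.} 172 (2010).
\bibitem{FKS} D. Fisher, B. Kalinin, R. Spatzier, Global rigidity of higher rank Anosov actions on tori and nilmanifolds, \emph{J. Amer. Math. Soc.} 26 (2013).
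\bibitem{FM} D. Fisher, G. Margulis, Local rigidity of affine actions of higher rank groups and lattices, \emph{Ann. of Math.} 170 (2009).
\bibitem{FT} C. Foias, R. Temam, Gevrey class regularity for the solutions of the Navier--Stokes equations, \emph{J. Funct. Anal.} 87 (1989).
\bibitem{GSp} A. Gorodnik, R. Spatzier, Exponential mixing of nilmanifold automorphisms, \emph{J. Anal. Math.} 123 (2014).
\bibitem{Gr} H. Grauert, On Levi's problem and the imbedding of real-analytic manifolds, \emph{Ann. of Math.} 68 (1958).
\bibitem{KSW} B. Kalinin, V. Sadovskaya, Z. J. Wang, Global smooth rigidity for toral automorphisms, preprint (2024).
\bibitem{KS} A. Katok, R. Spatzier, First cohomology of Anosov actions of higher rank abelian groups and applications to rigidity, \emph{Publ. Math. IH\'ES} 79 (1994).
\bibitem{Ka} Y. Katznelson, Ergodic automorphisms of $T^n$ are Bernoulli shifts, \emph{Israel J. Math.} 10 (1971).
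\bibitem{KM} D. Kleinbock, G. Margulis, Bounded orbits of nonquasiunipotent flows on homogeneous spaces, \emph{Amer. Math. Soc. Transl.} 171 (1996).
\bibitem{Ll} R. de la Llave, Analytic regularity of solutions of Livsic's cohomology equation and some applications to analytic conjugacy of hyperbolic dynamical systems, \emph{Ergodic Theory Dynam. Systems} 17 (1997).
\bibitem{SW} L. Stolovitch, X. Wu, Ueda foliation problem for complex tori, preprint (2024).
\bibitem{SZ} L. Stolovitch, Z. Zhao, Local rigidity of actions of isometries on compact real analytic Riemannian manifolds, preprint (2023).
\bibitem{Ve} W. Veech, Periodic points and invariant pseudomeasures for toral endomorphisms, \emph{Ergodic Theory Dynam. Systems} 6 (1986).
\bibitem{VW} K. Vinhage, Z. J. Wang, Local rigidity of higher rank homogeneous abelian actions: a complete solution via the geometric method, \emph{Geom. Dedicata} 200 (2019).
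\end{thebibliography}

\end{document}
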